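\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\rb}{\bar\rho}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Frob}{Frob}

\title{Fermat equations of signature $(p,p,r)$ for almost all exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

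\begin{abstract}
For fixed integers $A,B,C$ and a fixed prime $r$ we study the primes $p$ for which $Ax^p+By^p=Cz^r$ has a solution with $x,y$ coprime and $|xy|>1$. There should be only finitely many such $p$, but this is known only for special coefficients. First, we prove the conjecture of Ivorra and Kraus on the case $r=2$ for a set of exponents of density one. Second, we prove an analogous result for $r=3$. Third, we treat every prime $r\ge5$ under explicit conditions on the coefficients. The method also solves $x^p+y^p=Cz^2$ and $x^p+y^p=Cz^3$ for every $C$ and almost all $p$. In all cases the number of exceptional $p\le P$ is $O(P/(\log P)^h)$ for any $h$. The proofs combine the modular method with two recent analytic results: a zero-free half-plane for Hecke $L$-functions and a bilinear estimate for shifted primes.
\end{abstract}

\maketitle

\section{Introduction}

The generalized Fermat conjecture predicts that for fixed non-zero integers $A,B,C$ and a fixed prime $r$ the equation
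\begin{equation}\label{eq:main}
Ax^p+By^p=Cz^r
\end{equation}
has no integer solution with $\gcd(x,y)=1$ and $|xy|>1$ once the prime $p$ is large enough. This would follow from the $abc$ conjecture. Darmon and Granville \cite{DG} proved that for each large $p$ there are finitely many solutions, but their theorem does not exclude any exponent.

Exponents have been excluded by the modular method. Darmon and Merel \cite{DM} solved the case $A=B=C=1$ for $r\in\{2,3\}$. Many further families of coefficients were treated by Bennett and Skinner \cite{BS} and Ivorra and Kraus \cite{IvK} for $r=2$, and by Bennett, Vatsal and Yazdani \cite{BVY} for $r=3$. There are also criteria in terms of $S$-unit equations (see \cite{CIKO}, \cite{KNO} for recent versions). For individual equations the symplectic method \cite{HK}, \cite{FK} sometimes rules out a positive proportion of the primes $p$. For $r\ge5$ one follows the program of Darmon \cite{Darmon}, and much less is known: the first examples with $|AB|\ne1$ were given recently by Azon \cite{Azon}, for $r=5$. We refer to \cite{RG} for a survey.

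All of this work attaches to a solution one of finitely many newforms, and then has to eliminate each of them. A solution with $xy=\pm1$ persists for every odd $p$, and produces a newform which cannot be eliminated by congruences. Ivorra and Kraus \cite{IvK} singled out the case where there is no such solution. They conjectured that if $r=2$ and none of the numbers $\pm A\pm B$ is $C$ times a square, then \eqref{eq:main} has no non-trivial solution for large $p$. Even then there are in general newforms which survive all the usual tests. For arbitrary coefficients we know of no earlier result giving the conjecture for infinitely many $p$.

Our main result is that the conjecture of Ivorra and Kraus holds for almost all $p$. We prove similar results for every odd prime $r$. Below we describe the approach briefly, and Section \ref{sec:overview} contains more details.

The oldest tool for ruling out a given exponent is Sophie Germain's: reduce modulo a prime $\ell=kp+1$ with $k$ small, so that there are only $k$ non-zero $p$th powers. For $Ax^p+By^p=Cz^p$ this usually leaves no solution with $\ell\nmid xyz$. Adleman and Heath-Brown \cite{AHB} and Fouvry \cite{Fouvry} proved the first case of Fermat's Last Theorem for infinitely many $p$ by counting the pairs $(k,\ell)$ for which it fails. In our signature, however, such primes give no obstruction at all.

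\begin{lemma}\label{lem:local}
Let $p\ne r$ and let $\ell=kp+1$ be a prime not dividing $ABC$. For any $u\in\F_\ell$ with $u^k=1$ there is a solution of \eqref{eq:main} in $\F_\ell$ with $xy\neq0$ and $(x/y)^p=u$.
\end{lemma}

\begin{proof}
Write $u=v^p$ and $c=(Au+B)/C$. If $c=0$, take $(x,y,z)=(v,1,0)$. Otherwise choose integers $i,j$ with $pi+1=rj$, and take $(x,y,z)=(vc^i,c^i,c^j)$.
\end{proof}

Kraus \cite{Kraus} observed that the primes $\ell=kp+1$ are nevertheless useful. Modulo $\ell$ the Frey curve is, up to twist, one of about $k$ curves, and one may compare their traces of Frobenius with the $\ell$th coefficient of the newform. This test is widely used in computations, one exponent at a time. We prove that it succeeds for almost all exponents.

Two things are needed. The test must fail for very few primes $\ell$, uniformly in $k$. We deduce this from the cyclotomic Hilbert irreducibility theorem of Dvornicich and Zannier \cite{DZ} and the zero-free half-plane for Hecke $L$-functions \cite{OAI-QRH}, \cite{Liu}. In addition, any reasonably dense set of primes $p$ must give rise to many primes $\ell=kp+1$ with $k=p^{o(1)}$. We deduce this from the bilinear estimate of \cite{OAI-PD}, \cite{OAI-PR}, using weights modelled on those of \cite{OAI-PR}. A related statement, on small primes in a fixed residue class to almost all moduli, is \cite[Corollary 37]{TC}. We need to control the prime factors of $k$ as well, and so we give a separate argument.

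The two analytic inputs are at present available as preprints. We state them in Section \ref{sec:prel} in the form in which we use them.

\section{Notation and conventions}

The letters $p,q,r,\ell,\lambda$ denote primes, and $v_q$ is the $q$-adic valuation. The integers $A,B,C$ are non-zero and pairwise coprime, and $C$ is free of $r$th powers. Implied constants may depend on $A,B,C$ and $r$. In the proofs $p$ is always large in terms of these.

A \emph{non-trivial solution} of \eqref{eq:main} is an integer solution with $\gcd(x,y)=1$ and $|xy|>1$. (For large $p$ the condition $\gcd(x,y)=1$ is equivalent to $\gcd(x,y,z)=1$, and a non-trivial solution has $z\ne0$.) We write $\mathcal{E}$ for the set of primes $p$ for which a non-trivial solution exists.

A set of positive integers is \emph{sparse} if for every $h$ it has $O_h(P/(\log P)^h)$ elements up to $P$. A sparse set of primes has density zero in the primes, and the sum of its reciprocals converges.

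Put $r^*=r$ if $r\le3$ and $r^*=2r$ if $r\ge5$. For an integer $N\ne0$ let
$$R(N)=\begin{cases}\{q: 2\nmid v_q(N)\} & \text{if } r=2,\\ \{q\nmid r^*: r\nmid v_q(N)\} & \text{if } r\ge3.\end{cases}$$

Let $K$ be the maximal real subfield of $\Q(\zeta_r)$, so that $K=\Q$ for $r\le3$. A newform means a cuspidal Hilbert newform over $K$ of parallel weight two and trivial character. The absolute Galois group of a field $F$ is $G_F$, and a bar over a Galois representation denotes its reduction.

\section{Results}

We begin with the conjecture of Ivorra and Kraus.

\begin{theorem}[The case $r=2$]\label{thm:2}
Let $r=2$. Assume that none of the integers $\pm A\pm B$ is of the form $Cz^2$ with $z\in\Z$. Then $\mathcal{E}$ is sparse. In particular, for a set of primes $p$ of density one the equation $Ax^p+By^p=Cz^2$ has no integer solution with $\gcd(x,y,z)=1$ and $xy\ne0$.
\end{theorem}

The assumption may be rewritten as
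\begin{equation}\label{eq:hyp}
|A|\ne|B|,\qquad R(A+B)\ne R(C),\qquad R(A-B)\ne R(C).
\end{equation}
In this form it makes sense for every $r$.

\begin{theorem}[The case $r=3$]\label{thm:3}
Let $r=3$ and assume \eqref{eq:hyp}. Then $\mathcal{E}$ is sparse.
\end{theorem}

For larger $r$ we need two more conditions.

\begin{theorem}[The case $r\ge5$]\label{thm:r}
Let $r\ge5$, and let $A$ and $B$ be free of $r$th powers. Assume \eqref{eq:hyp}, and assume that each of $AB$ and $C$ has a prime factor not dividing $2r$. Then $\mathcal{E}$ is sparse.
\end{theorem}

The assumptions can be checked by factoring five integers, and no newforms have to be computed. For example, the three theorems together show that for any prime $r\ne7$ the equation $x^p+3y^p=7z^r$ has no non-trivial solution for almost all $p$.

For $r\le3$ we can also treat the case $|A|=|B|$, with no condition on $C$. This extends the theorem of Darmon and Merel to all $C$, at the cost of a sparse set of exponents.

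\begin{theorem}[The case $A=B=1$]\label{thm:11}
Let $r\in\{2,3\}$ and $C\ne0$. The set of primes $p$ for which $x^p+y^p=Cz^r$ has a non-trivial solution is sparse.
\end{theorem}

Finally, the restriction to prime exponents can be dropped.

\begin{corollary}[Composite exponents]\label{cor:n}
In the situation of any of Theorems \ref{thm:2}--\ref{thm:11}, the set of integers $n\ge2$ for which $Ax^n+By^n=Cz^r$ has a non-trivial solution is sparse.
\end{corollary}

\begin{proof}
Every prime factor of such an $n$ lies in $\mathcal{E}$. The number of $n\le P$ with no prime factor above $\exp(\sqrt{\log P})$ is $O(P\exp(-\frac12\sqrt{\log P}))$. The other $n$ are of the form $mp$ with $p\in\mathcal{E}$ and $P/m>\exp(\sqrt{\log P})$. Their number is $\ll_h\sum_{m\le P}P/(m(\log P)^{h/2})$ for every $h$.
\end{proof}

We do not prove that $\mathcal{E}$ is finite, and our constants are ineffective. See also Remark \ref{rem:limits}.

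\section{Overview of the method}\label{sec:overview}

\subsection{Kraus's test}

A non-trivial solution gives an abelian variety $J$ over $K$, which is an elliptic curve if $r\le3$. Up to a quadratic twist, $J$ is the member $J_u$ of a fixed one-parameter family, where $u=(x/y)^p$. Modularity and level lowering show that $J$ is congruent modulo $p$ to a newform $f$ from a finite set independent of $p$.

Let $\ell=kp+1$ be a prime that splits in $K$, with $k=p^{o(1)}$, and let $\fl\mid\ell$. Traces of Frobenius at $\fl$ are much smaller than $p$, so the congruence becomes an equality. Apart from degenerate cases we get
\begin{equation}\label{eq:test}
a_\fl(f)=\pm a_\fl(J_u)\quad\text{for some } u\in\F_\ell \text{ with } u^k=1.
\end{equation}
This condition involves only $k$ and $\ell$. We may therefore count the primes $\ell$ satisfying it for all exponents $p$ at once, in the spirit of \cite{AHB}.

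\subsection{Counting the failures of the test}

The element $u$ is the reduction of a complex root of unity $\zeta$. Thus \eqref{eq:test} says that two Galois representations over $K(\zeta_k)$, attached to $f$ and to $J_\zeta$, have the same trace up to sign at a prime above $\ell$. Suppose that $f$ occurs for at least $P/(\log P)^h$ exponents $p\in(P,2P]$. We reach a contradiction in four steps.
\begin{itemize}
\item[(i)] These exponents give at least $P$ primes $\ell=kp+1$ with $k=P^{o(1)}$ and with $k/2$ free of small prime factors. Tools: Vaughan's identity and the bilinear estimate.
\item[(ii)] For all but finitely many $\zeta$ the two representations are independent. By the shape of $k$, this covers all relevant $\zeta\ne\pm1$. Tool: cyclotomic Hilbert irreducibility.
\item[(iii)] The representations are also independent for $\zeta=\pm1$. Tool: inertia at a prime supplied by \eqref{eq:hyp}.
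\item[(iv)] For independent representations the traces agree at only $P^{1-c}$ of the primes in question, with a loss polynomial in $k$. Tool: the Chebotarev density theorem with a power saving.
\end{itemize}

\subsection{The dependence on $r$}

Steps (i), (ii) and (iv) are the same for all $r$. For $r=2$ the prime in step (iii) may be $2$, and we then compare wild conductors. We also need to know that $J[p]$ is irreducible and that $f$ has no complex multiplication. For $r\le3$ both follow from a theorem of Lemos. No such theorem is available for $r\ge5$, and we use instead the prime factors of $C$ and $AB$ assumed in Theorem \ref{thm:r}.

\section{Preliminaries}\label{sec:prel}

The first input is a zero-free half-plane. It was proved by OpenAI \cite{OAI-QRH} for Dirichlet $L$-functions and over $\Q(\sqrt{-3})$. We use the extension to all number fields given by Liu \cite{Liu}, who follows a strategy of Cureton and Thorner. One may take $\eta=1/8$, but the value is irrelevant to us.

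\begin{theorem}[\cite{OAI-QRH}, \cite{Liu}]\label{thm:qrh}
There is an absolute constant $\eta\in(0,1/2)$ such that no finite-order Hecke $L$-function of a number field vanishes in $\operatorname{Re}s>1-\eta$.
\end{theorem}

The method of Lagarias and Odlyzko \cite{LO} now gives a Chebotarev theorem with a power saving (see also \cite{FSW}). We need only an upper bound.

\begin{lemma}\label{lem:cheb}
Let $M/F$ be a Galois extension of number fields with group $G$, let $d_M$ be the absolute discriminant of $M$, and let $\mathcal{C}\subset G$ be stable under conjugation. The number of primes of $F$ of norm at most $X$ which are unramified in $M$ and have Frobenius in $\mathcal{C}$ is
$$\ll\frac{|\mathcal{C}|}{|G|}\left(X+X^{1-\eta}\log(2d_M)\right),$$
with an absolute implied constant.
\end{lemma}

\begin{proof}
We may assume that $\mathcal{C}$ is the class of an element $\sigma$. With $H=\langle\sigma\rangle$ we have
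$$1_{\mathcal{C}}=\frac{|\mathcal{C}|}{|G|}\sum_{\psi\in\widehat H}\overline{\psi(\sigma)}\operatorname{Ind}_H^G\psi .$$
Apply the explicit formula to each Hecke $L$-function $L(s,\psi)$, with a fixed smooth majorant of a dyadic interval. The product of these functions is $\zeta_M$. Together they therefore have one pole, and $O(\log d_M+[M:\Q]\log(2+|T|))$ zeros in the critical strip with imaginary part in $[T,T+1]$. By Theorem \ref{thm:qrh}, a zero at height $T$ contributes $O(X^{1-\eta}(1+|T|)^{-2})$. Since $[M:\Q]\ll\log(2d_M)$, the lemma follows on summing over dyadic intervals.
\end{proof}

The second input needs some notation. For large $X$ put $L=\log X$ and $W=\exp(L^{0.24})$. An integer is \emph{rough} if it has no prime factor up to $W$. Given $\kappa\ge1$ and fixed exponents $0.1<a_1<\dots<a_\kappa<0.2$, let $\mathcal{P}_i$ be the set of primes in $[\exp(L^{a_i}),\exp(2L^{a_i})]$, and let $\mathcal{P}=\bigcup_i\mathcal{P}_i$. Let $\omega_i(n)$ be the number of primes of $\mathcal{P}_i$ dividing $n$, and put
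$$V_i=\sum_{q\in\mathcal{P}_i}\frac1q=\log2+o(1),\qquad \mathcal{W}(n)=\prod_{i=1}^\kappa\frac{2^{1-\omega_i(n)}\omega_i(n)}{V_i}.$$
Note that $\mathcal{W}(n)\ll_\kappa1$. The following is \cite[Lemma 10.2]{OAI-PR}, in the form recorded in \cite[Section 4]{OAI-SPR}. It is the version of \cite[Theorem 3.1]{OAI-PD} for general coefficients.

\begin{theorem}[\cite{OAI-PD}, \cite{OAI-PR}]\label{thm:typeII}
Fix $\delta,c,D>0$, and let $\kappa$ be large enough in terms of these. Let $H_1,H_2\ge X^\delta$ and $H_1H_2\asymp X$. Let $F$ be a function on the positive integers with $|F|\le1$ and $F(qn)=F(n)$ for all $n$ and all $q\in\mathcal{P}$. Let $\alpha_m$ and $\beta_n$ be bounded by $L^c$ and supported on the rough integers in $[H_1,2H_1]$ and $[H_2,2H_2]$, respectively. Assume that for every fixed $E$ one has
$$\sum_m\alpha_m\chi(m)m^{it}\ll_EH_1L^{-E}$$
for all Dirichlet characters $\chi$ of modulus at most $L^E$ and all $|t|\le XL^E$. Then
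$$\sum_{m,n}\alpha_m\beta_nF(mn-1)\mathcal{W}(mn-1)\ll XL^{-D}.$$
The implied constant depends only on the fixed parameters, including the $a_i$, and on the implied constants in the assumptions.
\end{theorem}

Next, let $F^{\mathrm{cyc}}$ denote the field generated over a number field $F$ by all roots of unity.

\begin{theorem}[{\cite[Corollary 1]{DZ}}]\label{thm:dz}
Let $\Phi\in F^{\mathrm{cyc}}[u,Y]$ be such that $\Phi(u^m,Y)$ is irreducible over $F^{\mathrm{cyc}}$ for all $1\le m\le\deg_Y\Phi$. Then $\Phi(\zeta,Y)$ is irreducible over $F^{\mathrm{cyc}}$ for all but finitely many roots of unity $\zeta$.
\end{theorem}

Finally, we recall a standard consequence of Goursat's lemma (compare \cite[Section 6]{Serre72}).

\begin{lemma}\label{lem:goursat}
Let $\lambda\ge5$, and let $\rb_1,\rb_2:G\to\GL_2(\F_\lambda)$ be representations with the same determinant. Assume that the image of $\rb_1$ contains $\SL_2(\F_\lambda)$. Then either $\rb_1(\ker\rb_2)=\SL_2(\F_\lambda)$, or $\rb_1\cong\rb_2\otimes\chi$ for a character $\chi$ with $\chi^2=1$.
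\end{lemma}

\begin{proof}
The group $\rb_1(\ker\rb_2)$ is a normal subgroup of $\SL_2(\F_\lambda)$, so it is either the whole group or central. In the latter case the projective image of $\rb_1$ is a quotient of the image of $\rb_2$. The image of $\rb_2$ is then non-solvable of order divisible by $\lambda$, so it contains $\SL_2(\F_\lambda)$. The quotient map induces an isomorphism of the two projective images. Any such isomorphism is conjugation by an element of $\mathrm{PGL}_2(\F_\lambda)$. Hence $\rb_1\cong\rb_2\otimes\chi$, and taking determinants gives $\chi^2=1$.
\end{proof}

\section{The Frey varieties}\label{sec:frey}

The constructions in this section are known (see \cite{DM}, \cite{BS}, \cite{BVY}, \cite{Darmon}, \cite{Azon}). We arrange them so that all $r$ can be treated together.

For $\alpha+\beta=s^r$ and $\alpha\beta\ne0$, let $J(\alpha,\beta,s)$ be the Jacobian of the curve
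\begin{align*}
V^2&=U^3+2sU^2+\beta U && \text{if } r=2,\\
V^2+3sUV+\beta V&=U^3 && \text{if } r=3,\\
V^2&=D_r(U,s^2)+2(\beta-\alpha) && \text{if } r\ge5.
\end{align*}
Here $D_r$ is the Dickson polynomial, defined by $D_r(Z+a/Z,a)=Z^r+(a/Z)^r$. In the elliptic cases we have
\begin{equation}\label{eq:inv}
\begin{aligned}
\Delta&=64\alpha\beta^2, & j&=64(4\alpha+\beta)^3/(\alpha\beta^2) && \text{if } r=2,\\
\Delta&=27\alpha\beta^3, & j&=27(\alpha+\beta)(9\alpha+\beta)^3/(\alpha\beta^3) && \text{if } r=3,
\end{aligned}
\end{equation}
and $(0,0)$ is a point of order $r$. For $r\ge5$ the discriminant is $(\alpha\beta)^{(r-1)/2}$ up to sign and powers of $2$ and $r$, and the Jacobian has real multiplication by $O_K$, defined over $K$ \cite{TTV}. In all cases the Tate module at a prime of $K$ gives a two-dimensional Galois representation with cyclotomic determinant. The traces of Frobenius at good primes lie in $O_K$ and do not depend on the choice of Tate module.

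Replacing $(\alpha,\beta,s)$ by $(\pi^r\alpha,\pi^r\beta,\pi s)$ changes the variety at most by the quadratic twist by $\pi$. Put
$$J_u=J(t,1-t,1),\qquad t=\frac{Au}{Au+B}.$$
To a non-trivial solution we attach
$$J=J(C^{r-1}Ax^p,\ C^{r-1}By^p,\ Cz).$$
This is a quadratic twist of $J_u$ with $u=(x/y)^p$, and then $t=Ax^p/(Cz^r)$.

Let $\fq$ be a prime of $K$ above $q\nmid r^*$, and let $\alpha,\beta,s\in\Z$. If $q\nmid\alpha\beta$, the reduction at $\fq$ is good. If $q\nmid s$ and $e=v_q(\alpha\beta)>0$, it is multiplicative. For $r\ge5$ this is seen by writing the curve as
$$V^2=(U+2s)g(U)^2-4\alpha=(U-2s)g(-U)^2+4\beta,$$
where $g$ has the simple roots $-s(\zeta_r^i+\zeta_r^{-i})$, $1\le i\le(r-1)/2$. The special fibre is a rational curve whose nodes all have thickness $e$, so the monodromy pairing is $e$ times a unimodular pairing. For $r\le3$ the number $v_q(\Delta)$ is $e$, $2e$ or $3e$. By the Tate--Raynaud uniformization, the following hold at such a multiplicative prime for every $\fp\mid p$:
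\begin{itemize}
\item[(a)] If $p\mid e$, then the $\fp$-torsion is unramified at $\fq$ when $q\ne p$, and finite flat when $q=p$. In the first case the trace of Frobenius is $\pm(N\fq+1)$, with a sign independent of $\fp$.
\item[(b)] If $p\nmid e$ and $q\ne p$, then inertia at $\fq$ acts on the $\fp$-torsion through a group of order $p$.
\end{itemize}

The next lemma describes the other kind of bad reduction. Call an abelian variety as above \emph{quiet at $q$} if inertia at the primes above $q$ acts with trace $\pm2$ on its $\fp$-torsion, for all $\fp\mid p$. This property is unchanged by quadratic twists.

\begin{lemma}\label{lem:inertia}
Let $q\nmid r^*p$, and let $t\in\Q\setminus\{0,1\}$ satisfy $v_q(t)=v_q(1-t)$. Then $J(t,1-t,1)$ has potentially good reduction above $q$. It is quiet at $q$ if and only if $r\mid v_q(t)$.
\end{lemma}

\begin{proof}
We have $v_q(t)\le0$. Let $\pi^r=1/t$. Over $K_\fq(\pi)$ the quadratic twist $J(1,(1-t)/t,\pi)$ has good reduction. Hence inertia acts on the Tate modules through a group of order dividing $2r$. If $r\mid v_q(t)$, then $K_\fq(\pi)/K_\fq$ is unramified, and inertia acts by $\pm1$.

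Let $r\nmid v_q(t)$. We claim that inertia does not act by $\pm1$ on all of the $\fp$-adic Tate modules. For $r\le3$ this would give good reduction over an extension of ramification index at most $2$, and so $6\mid v_q(\Delta)$. But $v_q(\Delta)=(r+1)v_q(t)$ by \eqref{eq:inv}. For $r\ge5$ it would imply that inertia acts on the $2$-torsion through a $2$-group. But the roots of $D_r(U,1)+2-4t$ have valuation $v_q(t)/r$.

So on some $\fp$-adic Tate module some element of inertia has eigenvalues $\xi^{\pm1}$, with $\xi^{2r}=1$ and $\xi\ne\pm1$. Its trace $\tau$ satisfies $\tau^2-4=(\xi-\xi^{-1})^2$, which is prime to $p$.
\end{proof}

We now attach a newform to the solution. It will matter that the same form works for all primes above $p$.

\begin{proposition}\label{prop:modular}
If $r\ge5$, assume that $A$ and $B$ are free of $r$th powers and that $R(AB)$ and $R(C)$ are non-empty. There is a finite set $\mathcal{F}$ of newforms with the following properties. Each $f\in\mathcal{F}$ has no complex multiplication, has eigenvalues in $O_K$, and has level supported on the primes dividing $r^*ABC$. For every non-trivial solution with $p$ large there is an $f\in\mathcal{F}$ such that
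$$\rb_{J,\fp}\cong\rb_{f,\fp}\quad\text{for all }\fp\mid p.$$
If $r\le3$, then $\rb_{J,p}$ is moreover surjective.
\end{proposition}

\begin{proof}
Outside $r^*ABC$ the variety $J$ has good reduction at the primes not dividing $xy$, and is in case (a) at the others. In particular, $J[\fp]$ is finite flat above $p$.

\emph{Irreducibility for $r\le3$.} Let $q\mid xy$. Then $|v_q(\alpha/\beta)|\ge p-O(1)$, and so $v_q(j)<0$ by \eqref{eq:inv}. Thus $J$ has no complex multiplication. Lemos \cite{Lemos}, building on \cite{DM}, proved that if such a curve over $\Q$ has a non-trivial rational cyclic isogeny, then its mod $p$ representation is surjective for all $p>37$.

\emph{Irreducibility for $r\ge5$.} We follow \cite{BCDF17}. Suppose that $J[\fp]$ has composition factors $\theta,\theta'$ of dimension one. By the semistable reduction theorem there is an even integer $c$, depending only on $r$, such that $\theta^c$ is unramified outside $p$. By Raynaud's theorem on finite flat group schemes, $\theta$ is given on inertia above $p$ by a product of fundamental characters with exponents $0$ or $1$. Class field theory then gives $s_\tau\in\{0,1\}$ such that
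$$\theta^c((a))\equiv\prod_{\tau\in\Gal(K/\Q)}\tau(a)^{cs_\tau}\pmod\fp$$
for all $a\in O_K$ prime to $p$.

Let $a$ run over a fixed set of fundamental units. The product is then $1$ modulo $\fp$, hence equal to $1$ since $p$ is large. By Dirichlet's unit theorem all $s_\tau$ are equal. Exchanging $\theta$ and $\theta'$ if necessary, we may assume that they vanish, so that $\theta$ has bounded order. By Lemma \ref{lem:inertia}, $J$ has potentially good reduction at a fixed prime $\fq$ above an element of $R(C)$. The eigenvalues of a Frobenius element at $\fq$ lie in a finite set of algebraic integers of absolute value $\sqrt{N\fq}$. One of them is congruent to a root of unity of bounded order modulo a prime above $p$. This is impossible for large $p$. As $\rb_{J,\fp}$ is odd, it is absolutely irreducible.

\emph{The image has order divisible by $p$.} For $r\le3$ this follows from surjectivity. For $r\ge5$ take $q\in R(AB)$, say $q\mid A$. If $q\mid y$, then $v_q(A)=v_q(Cz^r)$ is a multiple of $r$, which is false. So $q\nmid ByCz$, and (b) applies with $e=v_q(A)+pv_q(x)$.

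\emph{Modularity and level lowering.} The variety $J$ is modular, by \cite{BCDT} for $r\le3$ and by the modularity theorem for Darmon's Jacobian $J_r^-$ in \cite{Azon} for $r\ge5$. Its conductor exponents are bounded in terms of $r$ \cite{BK}. The level lowering theorems of Ribet \cite{Ribet}, and of Fujiwara, Jarvis and Rajaei, remove from the level every multiplicative prime at which the irreducible representation $\rb_{J,\fp}$ is unramified or finite flat. (See the proof of \cite[Theorem 7]{FS}, and \cite{Azon} for the present Jacobians.) Hence there is a finite set $\mathcal{F}_0$ of newforms, stable under Galois conjugation and with levels supported on $r^*ABC$, with the following property. For each $\fp\mid p$ there is an $f_\fp\in\mathcal{F}_0$ giving rise to $\rb_{J,\fp}$ modulo a prime of $\overline\Q$ above $\fp$.

\emph{Independence of $\fp$.} Fix a finite set $Q$ of primes of $K$, not dividing $r^*ABC$, whose eigenvalues distinguish the forms in $\mathcal{F}_0$. For $\fq\in Q$ the trace of $\Frob_\fq$ on $J[\fp]$ is the reduction of $a_\fq(J)$ or of $\pm(N\fq+1)$. This element of $O_K$ is independent of $\fp$ and lies in a fixed finite set. As $p$ is large, it equals $a_\fq(f_\fp)$. So $f=f_\fp$ is independent of $\fp$ and is fixed by $G_K$. Finally, $f$ has no complex multiplication, since otherwise the image of $\rb_{f,\fp}$ would have order prime to $p$.
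\end{proof}

For $f\in\mathcal{F}$, let $\mathcal{E}_f$ be the set of $p$ for which some non-trivial solution gives rise to $f$. It suffices to show that each $\mathcal{E}_f$ is sparse.

\section{Eliminating a newform for almost all exponents}\label{sec:elim}

Let $\epsilon\in\{1,-1\}$ with $A\epsilon+B\neq0$. We say that $f$ \emph{matches} $\epsilon$ if $a_\fq(f)^2=a_\fq(J_\epsilon)^2$ for all but finitely many primes $\fq$ of $K$. This is the only situation in which Kraus's test fails for many exponents.

\begin{proposition}\label{prop:elim}
If $f\in\mathcal{F}$ matches neither $1$ nor $-1$, then $\mathcal{E}_f$ is sparse.
\end{proposition}

The auxiliary primes come from the following result, whose proof we postpone to Section \ref{sec:aux}.

\begin{proposition}\label{prop:aux}
Fix an odd prime $r_0$ and $h\ge1$. Let $P$ be large, and let $\mathcal{A}$ be a set of at least $P/(\log P)^h$ primes in $(P,2P]$. Then there are at least $P$ primes $\ell\equiv-1\pmod{r_0}$ of the form $\ell=2gp+1$, where $p\in\mathcal{A}$, $2g\le\exp((\log P)^{1/5})$, and every prime factor of $g$ exceeds $\exp((\log P)^{1/10})$.
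\end{proposition}

We first bound the number of coincidences between the traces of two independent representations.

\begin{lemma}\label{lem:count}
Fix $\lambda\ge5$. Let $F$ be a number field, and let $N$ be a positive integer divisible by $\lambda$ and by all primes ramified in $F$. Let $\rho_1,\rho_2:G_F\to\GL_2(\Z_\lambda)$ be unramified outside $N$, with cyclotomic determinant, and assume that $\rb_1(\ker\rb_2)=\SL_2(\F_\lambda)$. Then the number of primes $\fL\nmid N$ of $F$ of norm at most $X$ such that
$$\tr\rho_1(\Frob_\fL)\in\{0,\ \pm2,\ \pm\tr\rho_2(\Frob_\fL)\}$$
is $\ll_\lambda[F:\Q]^2X^{1-\eta/18}\log N$.
\end{lemma}

\begin{proof}
The group $\ker\rb_2/\ker\rho_2$ is pro-$\lambda$, and $\SL_2(\F_\lambda)$ is perfect. Hence $\rho_1(\ker\rho_2)$ is a closed subgroup of $\SL_2(\Z_\lambda)$ which maps onto $\SL_2(\F_\lambda)$. By \cite[IV.3.4, Lemma 3]{Serre68} it equals $\SL_2(\Z_\lambda)$.

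Let $m=\lambda^n$, and let $M$ be the extension of $F$ cut out by $(\rho_1,\rho_2)$ modulo $m$. Its Galois group $G$ contains $\SL_2(\Z/m)\times1$. On a coset of this subgroup $\rho_2$ is constant, while $\rho_1$ runs over the $\gg m^3$ matrices of a given determinant. A congruence $bc\equiv e\pmod m$ has at most $\sum_{b\bmod m}\gcd(b,m)\le(n+1)m$ solutions. So at most $(n+1)m^2$ of these matrices have a given trace. The primes to be counted therefore have Frobenius in a conjugation-stable set $\mathcal{C}$ with $|\mathcal{C}|/|G|\ll n/m$.

We have $[M:\Q]\le m^8[F:\Q]$, and the usual bound for the different gives
$$\log d_M\le[M:\Q]\sum_{q\mid N}(\log q+\log[M:\Q])\ll m^{16}[F:\Q]^2\log N.$$
Now apply Lemma \ref{lem:cheb} with $m\asymp X^{\eta/17}$.
\end{proof}

From now on $\lambda$ is a large prime which splits completely in $K$. We fix a prime of $K$ above it, and write $\rho_f$ and $\rho_u$ for the corresponding representations attached to $f$ and $J_u$. They take values in $\GL_2(\Z_\lambda)$. For large $\lambda$ we have the following two facts.
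\begin{itemize}
\item The image of $\rb_f$ contains $\SL_2(\F_\lambda)$, since $f$ has no complex multiplication. See \cite{Serre72} for $K=\Q$ and \cite[Proposition 0.1]{Dimitrov} in general.
\item For an indeterminate $u$, the image of $G_{\overline\Q(u)}$ under $\rb_u$ is $\SL_2(\F_\lambda)$. For $r\le3$ this holds for any elliptic curve with non-constant $j$-invariant, by Igusa's theorem. For $r\ge5$ the image is an irreducible subgroup of $\SL_2(\F_\lambda)$ of order divisible by $\lambda$ \cite[Theorem 1.10]{Darmon}, and hence is the whole group.
\end{itemize}

\begin{lemma}\label{lem:indep}
For all but finitely many roots of unity $\zeta$ we have
$$\rb_\zeta(G_{K^{\mathrm{cyc}}}\cap\ker\rb_f)=\SL_2(\F_\lambda).$$
\end{lemma}

\begin{proof}
Let $F_0$ be the number field cut out by $\rb_f$. It contains $\zeta_\lambda$. So $\rb_u$ cuts out a regular Galois extension of $F_0(u)$ with group $\SL_2(\F_\lambda)$. Let $\Phi\in F_0[u,Y]$ be the minimal polynomial of a primitive element that is integral over $F_0[u]$. As $\SL_2(\F_\lambda)$ is perfect, $\Phi$ remains irreducible over the cyclic extensions $\overline\Q(u^{1/m})$ of $\overline\Q(u)$. Thus $\Phi(u^m,Y)$ is absolutely irreducible for all $m$.

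By Theorem \ref{thm:dz}, $\Phi(\zeta,Y)$ is irreducible over $F_0^{\mathrm{cyc}}$ for all but finitely many $\zeta$. With finitely many further exceptions, its roots generate over $F_0^{\mathrm{cyc}}$ the field cut out by $\rb_\zeta$. That field then has degree $|\SL_2(\F_\lambda)|$ over $F_0^{\mathrm{cyc}}$, as claimed.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:elim}]
For each $\epsilon=\pm1$ with $A\epsilon+B\ne0$, choose a prime $\fq$ which is good for $f$ and $J_\epsilon$ and has $a_\fq(f)^2\ne a_\fq(J_\epsilon)^2$. There is at least one such $\epsilon$. Fix $\lambda$ as above, prime to these $\fq$ and to the differences $a_\fq(f)^2-a_\fq(J_\epsilon)^2$. By Lemma \ref{lem:goursat},
\begin{equation}\label{eq:indepeps}
\rb_f(\ker\rb_\epsilon)=\SL_2(\F_\lambda).
\end{equation}

If $\mathcal{E}_f$ is not sparse, then for some $h$ and arbitrarily large $P$ the set $\mathcal{A}=\mathcal{E}_f\cap(P,2P]$ has at least $P/(\log P)^h$ elements. Put $T=\exp((\log P)^{1/5})$ and $X=3PT$. Proposition \ref{prop:aux} with $r_0=\max(r,3)$ gives at least $P$ primes $\ell=kp+1\le X$ with $p\in\mathcal{A}$ and $k=2g\le T$. They split completely in $K$, and they satisfy $\ell\equiv3\pmod4$. We show that there are only $o(P)$ such primes.

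For each $\ell$ take a solution with exponent $p$ giving rise to $f$, and a prime $\fl\mid\ell$ of $K$. By Proposition \ref{prop:modular} and (a), $a_\fl(f)$ is congruent modulo $pO_K$ to $a_\fl(J)$ if $\ell\nmid xy$, and to $\pm(\ell+1)\equiv\pm2$ if $\ell\mid xy$. By the Weil bound and the Ramanujan bound \cite{Blasius}, all conjugates of the difference have absolute value at most $4\sqrt\ell<p$. Hence
$$a_\fl(f)=a_\fl(J)\ \text{ if }\ell\nmid xy,\qquad a_\fl(f)=\pm2\ \text{ if }\ell\mid xy.$$
There are three cases.

\emph{Case 1: $\ell\mid xy$.} By \eqref{eq:indepeps} we may apply Lemma \ref{lem:count} to $(\rho_f,\rho_\epsilon)$ over $K$. This gives $O(X^{1-\eta/18})$ possibilities for $\ell$.

\emph{Case 2: $\ell\mid z$.} Then $\ell\nmid xy$, and $Ax^p\equiv-By^p\pmod\ell$ gives $\ell\mid A^k-B^k$. If $|A|\ne|B|$, then $\ell$ divides the non-zero integer $\prod_{k\le T}(A^k-B^k)$, which has $O(T^2)$ prime factors. If $|A|=|B|$, then $r\le3$, and $J$ reduces to $V^2=U^3+\beta U$ or to $V^2+\beta V=U^3$. Since $\ell\equiv11\pmod{12}$, these curves are supersingular. So $a_\fl(f)=0$, and we conclude as in Case 1.

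\emph{Case 3: $\ell\nmid xyz$.} Let $\fL$ be a prime of $F=K(\zeta_k)$ above $\fl$. It has norm $\ell$, and $(x/y)^p\equiv\zeta\pmod\fL$ for a $k$th root of unity $\zeta$. The number $A\zeta+B$ is a unit at $\fL$, and the reductions of $J$ and $J_\zeta$ are quadratic twists of each other. Therefore
$$\tr\rho_\zeta(\Frob_\fL)=\pm\tr\rho_f(\Frob_\fL).$$
If $\zeta=\pm1$, we again conclude as in Case 1. Otherwise the order of $\zeta$ is divisible by a prime factor of $g$, and so tends to infinity with $P$. By Lemma \ref{lem:indep} we may then apply Lemma \ref{lem:count} to $(\rho_\zeta,\rho_f)$ over $F$, with
$$N=r^*\lambda k\,|ABC\cdot N_{F/\Q}(A\zeta+B)|.$$
Here $[F:\Q]\ll T$ and $\log N\ll T$. For given $k$ and $\zeta$ there are thus $O(T^3X^{1-\eta/18})$ possibilities for $\ell$, including those dividing $N$. There are at most $T^2$ pairs $(k,\zeta)$.

In total we have $O(T^5X^{1-\eta/18})$ primes $\ell$. Since $T=P^{o(1)}$, this is $o(P)$, a contradiction.
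\end{proof}

\section{The case $r\ge3$ -- Proof of Theorems \ref{thm:3} and \ref{thm:r}}\label{sec:odd}

The argument of this section is also used for $r=2$, so we let $r$ be any prime and assume \eqref{eq:hyp}. By Proposition \ref{prop:elim} it is enough to show that a newform $f$ which matches some $\epsilon$ does not arise from any solution with $p$ large. Suppose that it does. By the Chebotarev density theorem,
\begin{equation}\label{eq:match}
(\tr\rb_{J,\fp})^2=(\tr\rb_{J_\epsilon,\fp})^2\quad\text{on } G_K,\text{ for all }\fp\mid p.
\end{equation}
By \eqref{eq:hyp} there is a prime $q$ lying in exactly one of the sets $R(C)$ and $R(A\epsilon+B)$. Since $A,B,C$ are pairwise coprime, $q\nmid AB$. Assume that $q\nmid r^*$, which is automatic for $r\ge3$.

For $J_\epsilon$ we have $v_q(t)=v_q(1-t)=-v_q(A\epsilon+B)$. By Lemma \ref{lem:inertia}, $J_\epsilon$ is quiet at $q$ if and only if $q\notin R(A\epsilon+B)$.

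Similarly, $J$ is quiet at $q$ if and only if $q\notin R(C)$. Indeed, if $q\nmid xy$, then $v_q(t)=v_q(1-t)=-v_q(Cz^r)$, and Lemma \ref{lem:inertia} applies. If $q\mid xy$, then $q\nmid Cz$ and the reduction is multiplicative, so that $J$ is quiet at $q$ and $q\notin R(C)$.

Hence exactly one of $J$ and $J_\epsilon$ is quiet at $q$. This contradicts \eqref{eq:match}, and both theorems follow.

\section{The case $r=2$ -- Proof of Theorem \ref{thm:2}}

Since $C$ is squarefree, the assumption of the theorem is equivalent to \eqref{eq:hyp}. By Section \ref{sec:odd} it remains to contradict \eqref{eq:match} when $q=2$. In this case $AB$ is odd. Write $A\epsilon+B=C'z'^2$ with $C'$ squarefree. Exactly one of $C$ and $C'$ is even. Let
$$J'=J(C'A\epsilon,\ C'B,\ C'z'),$$
which is a quadratic twist of $J_\epsilon$. As $\rb_{J,p}$ is surjective, Lemma \ref{lem:goursat} and \eqref{eq:match} give
\begin{equation}\label{eq:twist}
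\rb_{J,p}\cong\rb_{J',p}\otimes\chi,\qquad\chi^2=1.
\end{equation}

Suppose first that $xy$ is even. By \eqref{eq:inv}, $v_2(j(J))$ equals $6-pv_2(x)$ or $12-2pv_2(y)$. This is negative and prime to $p$, so inertia at $2$ acts on $J[p]$ through a group of order divisible by $p$. On the other hand, $v_2(j(J'))=6$, so inertia acts on $J'[p]$ through a group of order dividing $24$. This contradicts \eqref{eq:twist}.

Suppose next that $xy$ is odd. Both curves then have the form
$$V^2=U^3+2cwU^2+cbU,\qquad b\text{ odd},\qquad v_2(\Delta)=6+3v_2(c),$$
with $c=C$ and $c=C'$, respectively. If $c$ is odd, Ogg's formula shows that the conductor exponent at $2$ is at most $6$. If $c$ is even, then $a_6=0$ and $v_2(b_8)=v_2(c^2b^2)=2$. Tate's algorithm gives type III and conductor exponent $v_2(\Delta)-1=8$.

So the $p$-torsion of one curve has Swan conductor at most $4$ at $2$, and that of the other has Swan conductor $6$. The determinants are unramified at $2$, so in each case the two ramification breaks are equal. Hence the upper ramification group $G^{5/2}$ of $\Q_2$ acts trivially on the first and non-trivially on the second. Every quadratic character of $G_{\Q_2}$ has conductor exponent at most $3$, and is therefore trivial on $G^{5/2}$. This again contradicts \eqref{eq:twist}.

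\section{The case $A=B=1$ -- Proof of Theorem \ref{thm:11}}

We may absorb $r$th powers dividing $C$ into $z$. Only $\epsilon=1$ satisfies $A\epsilon+B\ne0$. By \eqref{eq:inv}, the curve $J_1$ has $j$-invariant $8000$ if $r=2$ and $54000$ if $r=3$. In both cases it has complex multiplication.

If some $f\in\mathcal{F}$ matched $1$, then by Lemma \ref{lem:goursat} the representation $\rb_f$ would be a twist of the mod $\lambda$ representation of $J_1$ for large $\lambda$. This is impossible, because the latter has solvable image and the image of the former contains $\SL_2(\F_\lambda)$. The theorem follows from Proposition \ref{prop:elim}.

\section{Auxiliary primes -- Proof of Proposition \ref{prop:aux}}\label{sec:aux}

Fix $\kappa$ as in Theorem \ref{thm:typeII} for $\delta=1/6$, $c=2$ and $D=h+3$, and fix any admissible $a_1,\dots,a_\kappa$. Choose $X$ so that
$$X=PG,\qquad G=\exp\left(\tfrac32L^{a_\kappa}\right),\qquad L=\log X.$$
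This is possible by continuity, and $L\sim\log P$. In this section $E$ denotes an arbitrarily large constant. Implied constants may depend on $E,h,r_0$ and the $a_i$, but not on $\mathcal{A}$.

\subsection{The weights}

Let $\mathcal{G}$ be the set of integers all of whose prime factors lie in $\mathcal{P}$. Fix a smooth function $\Psi$ with values in $[0,1]$, supported in $[1,2]$ and equal to $1$ on $[4/3,5/3]$. Put
$$b_g=\Psi(g/G)\mathcal{W}(g)1_{g\in\mathcal{G}}.$$
Then $b_g\ll1$, and we claim that
\begin{equation}\label{eq:mass}
\sum_gb_g\gg G/L.
\end{equation}
Let $g'=q_1\cdots q_{\kappa-1}$ with $q_i\in\mathcal{P}_i$, so that $\log g'=o(L^{a_\kappa})$. The interval $[4G/(3g'),5G/(3g')]$ contains $\gg G/(g'L)$ primes $q$. They all lie in $\mathcal{P}_\kappa$, and $b_{g'q}\gg1$. Since $\sum1/g'=V_1\cdots V_{\kappa-1}\gg1$, the claim follows.

Define $w(n)=b_g$ if $n\equiv-1\pmod{r_0}$ and $n=2gp+1$ with $g\in\mathcal{G}$ and $p\in\mathcal{A}$. Such a representation is unique. Put $w(n)=0$ for all other $n$. Then $w$ is bounded and supported in $[2X,9X]$, and every prime in its support has the properties required in the proposition. For $j\in\{0,1\}$ put
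$$Z_j=\frac1{r_0-1}\sum_g\sum_{p\in\mathcal{A}}b_g(\log2gp)^j.$$
We have $Z_j\ll XL^j$, and \eqref{eq:mass} gives $Z_0\gg XL^{-h-1}$. We will prove that
\begin{equation}\label{eq:goal}
\sum_{n\text{ rough}}\Lambda(n)w(n)\gg Z_0.
\end{equation}
Higher prime powers contribute $O(X^{1/2}L)$. So \eqref{eq:goal} gives $\gg PGL^{-h-2}$ primes in the support of $w$, which is more than $P$.

\subsection{The M\"obius function on rough numbers}

We claim that for $y\ge X^{1/6}$, for $\chi$ of modulus at most $X$ and for $|t|\le X^2$ one has
\begin{equation}\label{eq:mu}
\sum_{\substack{m\le y\\ m\text{ rough}}}\mu(m)\chi(m)m^{it}\ll Ly^{1-1/(2\log W)}.
\end{equation}
Note that $y^{-1/(2\log W)}\le\exp(-L^{0.76}/12)$.

Let $M(y)$ be the same sum without the roughness condition. By Theorem \ref{thm:qrh}, Littlewood's bound for $1/L(s,\chi)$ and Perron's formula, we have $M(y)\ll_\varepsilon y^{1-\eta/2}(Xy)^\varepsilon$ for all $y\ge1$. The left side of \eqref{eq:mu} equals $\sum_e\chi(e)e^{it}M(y/e)$, where $e\le y$ runs over the integers with no prime factor above $W$. The terms with $e\le\sqrt y$ contribute $O(Ly^{1-\eta/5})$. By Rankin's trick the others contribute at most
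$$y^{1-1/(2\log W)}\prod_{q\le W}\left(1-q^{-1+1/\log W}\right)^{-1}\ll Ly^{1-1/(2\log W)}.$$
This proves \eqref{eq:mu}.

It follows that the series
$$\sum_{d\text{ rough}}\frac{\mu(d)}{d^s}=\frac1{\zeta(s)}\prod_{q\le W}(1-q^{-s})^{-1}$$
converges in a neighbourhood of $s=1$. At $s=1$ it vanishes and has derivative $1/V(W)$, where $V(W)=\prod_{q\le W}(1-1/q)$. Put $U=X^{1/5}$. Bounding the tails by \eqref{eq:mu} and partial summation, we obtain
\begin{equation}\label{eq:M01}
\sum_{\substack{d\le U\\ d\text{ rough}}}\frac{\mu(d)}d\ll L^{-E},\qquad-\sum_{\substack{d\le U\\ d\text{ rough}}}\frac{\mu(d)\log d}d=\frac1{V(W)}+O(L^{-E}).
\end{equation}

\subsection{Type I sums}

We first check that for $j\in\{0,1\}$ and all coprime $a,d$,
\begin{equation}\label{eq:SW}
\sum_{g\equiv a\ (d)}b_g(\log2g)^j-\frac1{\phi(d)}\sum_{(g,d)=1}b_g(\log2g)^j\ll GL^{-E}.
\end{equation}
This is trivial for $d>L^{E+2}$, so let $d\le L^{E+2}$. Only $O(G\exp(-L^{0.1}))$ integers $g\le2G$ are divisible by the square of a prime in $\mathcal{P}_\kappa$. For all other $g$, expanding the factor $\omega_\kappa(g)$ in $\mathcal{W}(g)$ gives
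$$b_g=\sum_{\substack{qg'=g\\ q\in\mathcal{P}_\kappa}}\Psi(qg'/G)c(g'),\qquad c(g')=1_{g'\in\mathcal{G}}\frac{2^{-\omega_\kappa(g')}}{V_\kappa}\prod_{i<\kappa}\frac{2^{1-\omega_i(g')}\omega_i(g')}{V_i}.$$
Both sides are bounded for every $g$, so we may use this expression throughout. Fix $g'$ coprime to $d$. Since $\log q\ge L^{0.1}$, the Siegel--Walfisz theorem applies to the sum over $q$. It shows that $g'$ contributes $O(GL^{-E-1}/g')$ to \eqref{eq:SW}. Summing over $g'\le2G$ proves \eqref{eq:SW}.

We now use the Bombieri--Vinogradov theorem for convolutions \cite[Theorem 17.4]{IK}. Let $\alpha$ be a sequence supported in $[1,M]$. Let $\beta$ be supported in $[1,N]$, with discrepancy at most $\|\beta\|_2N^{1/2}\Delta^9$ in every reduced residue class, where $0<\Delta\le1$. The theorem states that the maximal discrepancies of $\alpha*\beta$ in reduced classes, summed over the moduli up to $Q$, are
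$$\ll\|\alpha\|_2\|\beta\|_2\left(\Delta(MN)^{1/2}+M^{1/2}+N^{1/2}+Q\right)(\log Q)^2.$$
We take $M=2P$, $N=2G$ and $Q=r_0X^{0.45}$, after writing $\log 2gp=\log2g+\log p$. By \eqref{eq:mass} and \eqref{eq:SW}, $\Delta$ may be any fixed negative power of $L$. For $(d,2r_0)=1$, the conditions $d\mid n$ and $n\equiv-1\pmod{r_0}$ put $gp$ in one reduced class modulo $r_0d$. We get
\begin{equation}\label{eq:BV}
\sum_{\substack{d\le X^{0.45}\\(d,2r_0)=1}}\left|\sum_{d\mid n}w(n)(\log n)^j-\frac{Z_j}{\phi(d)}\right|\ll XL^{-E}.
\end{equation}
Here we have used $\log n=\log2gp+O(1/X)$. We have also dropped the condition $(g,d)=1$ from the main term, at a total cost of $O(XL^2\sum_{q\in\mathcal{P}}q^{-2})$.

Next we insert the roughness condition. The support of $w$ is coprime to $2r_0$. For each rough $d\le X^{0.4}$, sift the multiples of $d$ by the primes $q\le W$ with $q\nmid2r_0$, using the fundamental lemma of the sieve \cite[Lemma 6.3]{IK} with level $X^{0.05}$. The sifting density is
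$$\Theta=\prod_{\substack{q\le W\\ q\nmid2r_0}}\left(1-\frac1{q-1}\right)\gg V(W),$$
and the relative error is $O(\exp(-L^{0.76}/20))$. A modulus factors in only one way as a rough number times a product of sifting primes. So the sum of all remainder terms is bounded by \eqref{eq:BV}. Finally, $\phi(d)=d(1+O(L/W))$ for rough $d\le X$. Hence
\begin{equation}\label{eq:typeI}
\sum_{\substack{d\le X^{0.4}\\ d\text{ rough}}}\Bigg|\sum_{\substack{d\mid n\\ n\text{ rough}}}w(n)(\log n)^j-\frac{\Theta Z_j}d\Bigg|\ll XL^{-E}.
\end{equation}

\subsection{Type II sums}

We claim that for any coefficients $|\beta_n|\le L$,
\begin{equation}\label{eq:typeIIsum}
\sum_{\substack{m,n>U\\ m,n\text{ rough}}}\mu(m)\beta_nw(mn)\ll XL^{1-D}.
\end{equation}
Split the sum into $O(L)$ dyadic boxes $H_1<m\le2H_1$, $H_2<n\le2H_2$, with $H_1,H_2\ge U$ and $H_1H_2\asymp X$. Write $\Psi(y)=\int\psi(t)y^{it}\,dt$, where $\psi$ is a Schwartz function. Define $F_t(2gp)=(2p)^{-it}$ for $g\in\mathcal{G}$ and $p\in\mathcal{A}$, and let $F_t$ vanish on all other integers. Then $|F_t|\le1$, and $F_t(qn)=F_t(n)$ for $q\in\mathcal{P}$. We have
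$$w(mn)=1_{mn\equiv-1\ (r_0)}\,\mathcal{W}(mn-1)\int\psi(t)G^{-it}(mn-1)^{it}F_t(mn-1)\,dt.$$

With an error $O(XL^{-E})$ in each box, we may restrict to $|t|\le L$ and replace $(mn-1)^{it}$ by $m^{it}n^{it}$. We detect the congruence by the characters $\chi_0$ modulo $r_0$. What remains is a sum as in Theorem \ref{thm:typeII}, with coefficients $\mu(m)\chi_0(m)m^{it}$ and $\beta_n\chi_0(n)n^{it}$ on the rough integers. The cancellation assumed there holds by \eqref{eq:mu}, uniformly in $t$ and $\chi_0$. So each box contributes $O(XL^{-D})$, and \eqref{eq:typeIIsum} follows.

\subsection{Conclusion}

For $n>U$, Vaughan's identity reads
$$\Lambda(n)=\sum_{\substack{d\mid n\\ d\le U}}\mu(d)\log\frac nd-\sum_{\substack{de\mid n\\ d,e\le U}}\mu(d)\Lambda(e)+\sum_{\substack{de\mid n\\ d,e>U}}\mu(d)\Lambda(e).$$
Multiply by $w(n)$ and sum over rough $n$, noting that all divisors of such $n$ are rough. The third sum has the form \eqref{eq:typeIIsum}, with $\beta_n=\sum_{e\mid n,\,e>U}\Lambda(e)$. In the first two sums the moduli are at most $U^2=X^{0.4}$ and their coefficients are $O(L)$, so \eqref{eq:typeI} applies. These two sums contribute
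$$\Theta\sum_{\substack{d\le U\\ d\text{ rough}}}\frac{\mu(d)}d\Bigg(Z_1-Z_0\log d-Z_0\sum_{\substack{e\le U\\ e\text{ rough}}}\frac{\Lambda(e)}e\Bigg)+O(XL^{-E}).$$
By \eqref{eq:M01} and the choice $D=h+3$, we conclude that
$$\sum_{n\text{ rough}}\Lambda(n)w(n)=\frac{\Theta}{V(W)}Z_0+O(XL^{-h-2}).$$
Since $\Theta\gg V(W)$ and $Z_0\gg XL^{-h-1}$, this proves \eqref{eq:goal} and the proposition.

\begin{remark}\label{rem:limits}
The method has two limits. First, it compares the total number of auxiliary primes for many exponents with the total number of primes at which Kraus's test fails. It cannot exclude that the test fails at every auxiliary prime of one particular exponent, and so it does not give the finiteness of $\mathcal{E}$.

Second, a newform matching $\epsilon$ passes the test at all but finitely many auxiliary primes, because by Lemma \ref{lem:local} the value $u=\epsilon$ is always possible modulo $\ell$. For $r=2$ we ruled out such forms under exactly the hypothesis of Ivorra and Kraus. For odd $r$ the condition \eqref{eq:hyp} is stronger than the absence of solutions with $xy=\pm1$. For instance, it fails when $A+B=C^2$, and we do not treat such coefficients.
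\end{remark}

\end{document}
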